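\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\U}{\mathcal{U}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\SH}{\mathcal{S}}
\newcommand{\Kls}{\mathcal{K}l}
\newcommand{\pD}{{}^{p}\!D}
\newcommand{\e}{\mathbf{e}}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Sym}{Sym}
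\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Kl}{Kl}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\title[Exponential sums to prime moduli]{Twisted cohomology of hypersurface complements and exponential sums to prime moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 11T55, 14F20; Secondary 11L05, 11K38, 32S60}
\keywords{hypersurface complement, local system, Artin vanishing, polynomial congruence, Kloosterman sum}

\begin{abstract}
We attach local systems on hypersurface complements to exponential sums whose modulus varies in $\F_q[t]$. Artin's vanishing theorem and a computation at infinity show that their cohomology is zero in a range proportional to the degree of the modulus. We deduce that the roots of an irreducible separable polynomial congruence of any degree $d\geq 2$ are equidistributed modulo the primes of $\F_q[t]$, for every fixed $q$ that is large in terms of $d$. For large fixed $q$ we also obtain a power saving in sums of Kloosterman sums over prime moduli, and Katz's horizontal Sato--Tate law up to an error $O(1/\log q)$.
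\end{abstract}

\maketitle

\section{Introduction}

The behavior of a complete exponential sum as its prime modulus varies has been studied mainly through two questions. The first asks whether the fractions $\nu/p$ are uniformly distributed, where $\nu$ runs over the roots modulo $p$ of an irreducible polynomial of degree $d\geq2$. Hooley \cite{Ho} proved this when all moduli are allowed. For prime moduli it is a theorem of Duke, Friedlander and Iwaniec \cite{DFI} and T\'oth \cite{To} when $d=2$, and a conjecture when $d\geq3$, see \cite{Hr}, \cite{KS}. The second is Katz's conjecture \cite{Ka1} that the angles of the Kloosterman sums $\Kl(a;p)$ follow the Sato--Tate law. Here sieve methods give sign changes for almost prime moduli, see \cite{FM}.

We treat both questions over $\F_q[t]$, with $q$ fixed and the degree $n$ of the prime $P$ tending to infinity. We know of no earlier solution in this setting of the first question for $d\geq3$, and of no earlier cancellation in the second. The function field analogue in \cite{KS} lets the constant field grow. The Sato--Tate theorem of Chai and Li \cite{CL} concerns different sums, formed with the trace character of the residue field, which are Frobenius traces of a single sheaf on a curve. The analogue of $e^{2\pi iu/p}$ also involves the derivative of $P$, see (\ref{residue}), and leads to a variety of dimension $n$. The closest work is on Gauss sums with varying modulus, which Ma \cite{Ma} treats by homological vanishing for braid groups. The local systems there are tame, whereas ours are wildly ramified.

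In section \S2 we recall the facts on perverse sheaves that we need, and define a local system $\LL$ on a hypersurface complement $\U$ of dimension $n$. Proposition \ref{trace} expresses a sum over primes through its cohomology. Definition \ref{nonres} gives a nonresonance condition, which Examples \ref{exroots} and \ref{exkl} verify for the two questions above.

In section \S3, Theorem \ref{global} shows that $H^j(\U,\LL)$ vanishes in a range proportional to $n$. The idea comes from Dimca and Maxim \cite[Theorems 3.2 and 3.6]{DM}, see also \cite{CDO}. They use Artin's theorem to inject the low degree twisted cohomology of an affine hypersurface complement into the cohomology of a boundary divisor, and then estimate the latter point by point. Sawin and Shusterman \cite{SS} use a similar comparison for short sums to a fixed modulus. In our case the local cohomology at a general boundary point need not vanish. We therefore repeat the step until we reach a stratum at infinity along which $r$ groups of roots collide. Theorem \ref{local} shows that each group contributes one degree of vanishing.

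In section \S4 we bound the relevant Betti numbers exponentially in $n$, see Corollary \ref{betti}. The constants of \cite{SFFK} grow factorially with the dimension, which is too fast for us. The argument combines Beilinson's basic lemma \cite{Be}, Katz's induction on hyperplane sections \cite{Ka3}, and a specialization inequality of the kind used by Wan and Zhang \cite{WZ}.

In the last section we derive the arithmetic results. If $F\in\F_q[t,X]$ is irreducible and separable of degree $d\geq2$ in $X$, Theorem \ref{roots} gives for the Weyl sums the bound
$$\sum_{\deg P=n}\ \sum_{F(t,\nu)\equiv0\ (P)}\e(h\nu/P)\ \ll_{F,h,q}\ C_d^{\,n}\,q^{n-n/(12d)}\qquad(0\neq h\in\F_q[t]),$$
where $C_d$ depends only on $d$. This settles the first question for all $q>C_d^{12d}$, in every characteristic. Corollary \ref{equi} gives the joint equidistribution of $\nu/P,\dots,\nu^{d-1}/P$. Theorem \ref{kloos} and Corollary \ref{st} give a power saving for Kloosterman sums over primes, their sign changes, and the Sato--Tate law up to $O(1/\log q)$. We do not obtain the exact Sato--Tate law for any fixed $q$.

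Varieties and their cohomology are taken over an algebraic closure $\Bbbk$ of $\F_q$, of characteristic $p$. Sheaves have coefficients in $\Ql\cong\mathbb C$ with $\ell\neq p$, and a local system is a lisse sheaf. Tate twists are dropped where Frobenius plays no role. A prime is a monic irreducible polynomial.

\section{Local Systems Attached to Exponential Sums}

\subsection{Sheaf-Theoretic Preliminaries}
We use the middle perversity. A local system on a smooth variety of dimension $n$ lies in $\pD^{\geq n}$. We write $b_c(X,K)=\sum_j\dim H^j_c(X,K)$.

\begin{lemma}\label{perv}
Let $\pi:X\to Y$ be a morphism of varieties and let $K\in\pD^{\geq a}(X)$.
\begin{enumerate}
\item[(a)] If $\pi$ is affine, then $R\pi_!$ preserves $\pD^{\geq a}$ and $R\pi_*$ preserves $\pD^{\leq a}$. In particular $H^j_c(X,K)=0$ for $j<a$ when $X$ is affine. Both direct images from the complement of a Cartier divisor preserve perverse sheaves.
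\item[(b)] If the fibers of $\pi$ have dimension at most $\delta$, then $R\pi_*K\in\pD^{\geq a-\delta}$. If $W\subset X$ is closed, then $H^j_W(X,K)=0$ for $j<a-\dim W$.
\item[(c)] The restriction of $K$ to a closed subset locally defined by one equation lies in $\pD^{\geq a-1}$.
\item[(d)] If $Y$ is a projective space and $i$ is the inclusion of the preimage of a general hyperplane, then $i^!K\cong i^*K[-2]$. If moreover $K$ is perverse, then so is $i^*K[-1]$.
\end{enumerate}
\end{lemma}

Part (a) is Artin's theorem. For (a), (b) and (c) see \cite[4.1 and 4.2.4]{BBD}. The isomorphism in (d) holds on the universal hyperplane, which is smooth over $X$. It passes to a general member by generic base change \cite[Th.~finitude, 1.9]{De1}.

Let $\LL$ be a local system on an open subset $U\subset X$ and let $x\in X$. We write $X_{(x)}$ for the strict henselization and put $U_x=U\times_XX_{(x)}$. The \emph{local cohomology} $H^*(U_x,\LL)$ is the stalk at $x$ of the derived direct image of $\LL$.

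Suppose that $z:X\to\A^1$ vanishes at $x$ and nowhere on $U$. Let $\eta$ be the generic point of $\A^1_{(0)}$ and let $\bar\eta$ be an algebraic closure. The complex
$$\Psi_x(U,\LL)=R\Gamma(U_x\times_\eta\bar\eta,\LL)$$
is the stalk of the nearby cycles of that direct image. It lies in degrees $\geq0$.

\begin{lemma}\label{psi}
\begin{enumerate}
\item[(a)] If $\Psi_x(U,\LL)$ lies in degrees $\geq r$, then $H^j(U_x,\LL)=0$ for $j<r$.
\item[(b)] The complex $\Psi_x$ is unchanged under pullback by a smooth morphism over $\A^1$.
\item[(c)] For a fiber product of triples $(X_l,U_l,x_l)$ over $\A^1$, the complex $\Psi_x$ of $\boxtimes_l\LL_l$ is $\bigotimes_l\Psi_{x_l}(U_l,\LL_l)$.
\end{enumerate}
\end{lemma}

Part (a) follows from the Hochschild--Serre spectral sequence and part (b) from smooth base change. Part (c) combines the K\"unneth formula for direct images over the field of $\eta$ \cite[4.2.7]{BBD} with Gabber's K\"unneth formula for nearby cycles \cite[Th\'eor\`eme 4.7]{Il}.

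\subsection{Local Systems on Hypersurface Complements}\label{setup}
Let $C$ be a smooth projective curve, possibly disconnected, with a finite map $t:C\to\PP^1$. Suppose that $t$ is \'etale over a dense open subset $A\subset\A^1$, and put $C^\circ=t^{-1}(A)$. Let $\K$ be a local system on $C^\circ\times\Gm$, and let $w$ be the coordinate on $\Gm$.

For $x=(x_1,\dots,x_n)\in C^n$ we write $t_i=t(x_i)$. The hypersurface complement
$$\U=\{x\in(C^\circ)^n:\ t_i\neq t_j\text{ for }i\neq j\}$$
is smooth and affine. On it we consider
$$g=\prod_i(t-t_i),\qquad w_i=g'(t_i)=\prod_{j\neq i}(t_i-t_j),\qquad \LL=\bigotimes_{i=1}^n(x_i,w_i)^*\K .$$

Let $\Conf_m\subset\A^m$ be the space of tuples $(s_1,\dots,s_m)$ with distinct entries. For \emph{fixed} points $\xi_1,\dots,\xi_m\in C^\circ$, define a local system on $\Conf_m$ by
$$\NN(\xi_1,\dots,\xi_m)=\bigotimes_{i=1}^m\Big(\xi_i,\prod_{j\neq i}(s_i-s_j)\Big)^*\K .$$

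\begin{defn}\label{nonres}
We call $\K$ \emph{nonresonant of order} $\kappa\geq2$ if the following hold.

\noindent (N1) $\K$ is tamely ramified along $C^\circ\times\{\infty\}$.

\noindent (N2) For infinitely many $y\in A$ there is an effective divisor $E_y$ of degree $\kappa$, supported on $t^{-1}(y)$, such that
$$H^0(\Conf_m,\NN(\xi_1,\dots,\xi_m))=0$$
whenever $\xi_1,\dots,\xi_m\in t^{-1}(y)$ and $\sum_i[\xi_i]\geq E_y$.
\end{defn}

\subsection{Sums over Primes as Traces of Frobenius}\label{sums}
Suppose that the data above are defined over $\F_q$, that $C$ is connected over $\F_q$ with $f$ geometric components, and that $\K$ is pure of weight $0$. Let $P$ be a prime of degree $n$ with a root $y\in A$, and put
$$K(P)=\sum_{x\in C(\F_{q^n}),\ t(x)=y}\tr\big(\Fr_{q^n}\mid\K_{(x,P'(y))}\big).$$
This is independent of the root $y$, and it is zero unless $f$ divides $n$. Sums of $K(P)$ run over the primes with roots in $A$.

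The symmetric group $S_n$ acts freely on $\U$, and $\LL$ is equivariant. For a representation $\rho$ of $S_n$, let $\LL_\rho$ be the descent of $\LL\otimes\rho$ to $\V=\U/S_n$. When $f\mid n$, let $\U'\subset\U$ be the open and closed part on which each component of $C$ carries $n/f$ of the coordinates. Every $\F_q$-point of $\V$ lies in $\V'=\U'/S_n$, because Frobenius permutes the components of $C$ transitively.

Let $\rho_i$ be the $i$-th exterior power of the standard representation of dimension $n-1$. Thus $\sum_i\dim\rho_i=2^{n-1}$. As in \cite{Sa}, these representations detect primes.

\begin{prop}\label{trace}
If $f\mid n$, then
$$n\sum_{\deg P=n}K(P)=\sum_{i,j}(-1)^{i+j}\tr\big(\Fr_q\mid H^j_c(\V',\LL_{\rho_i})\big).$$
\end{prop}

\begin{proof}
For $\sigma\in S_n$, the number $\sum_i(-1)^i\tr\rho_i(\sigma)=\det(1-\rho_1(\sigma))$ is $n$ if $\sigma$ is an $n$-cycle, and $0$ otherwise. The points of $\V(\F_q)$ at which Frobenius acts as an $n$-cycle correspond to the pairs $(P,x)$ in the definition of $K(P)$. At such a point Frobenius permutes the $n$ tensor factors of $\LL$ cyclically. Its trace is therefore that of $\Fr_{q^n}$ on one factor. Now apply the Grothendieck--Lefschetz trace formula.
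\end{proof}

\subsection{Two Examples}
Fix a nontrivial additive character $\psi$ of $\F_q$. For $\alpha\in\F_q((t^{-1}))$, let $\e(\alpha)$ be the value of $\psi$ on the coefficient of $t^{-1}$ in $\alpha$. If $g$ is monic and squarefree of degree $n$, partial fractions show that the coefficient of $t^{-1}$ in $u/g$ is $\sum_{g(y)=0}u(y)/g'(y)$. This is also the coefficient of $t^{n-1}$ in the remainder of $u$ modulo $g$. For a prime $P$ with root $y$ we get
\begin{equation}\label{residue}
\e(u/P)=\psi\big(\Tr_{\F_{q^n}/\F_q}(u(y)/P'(y))\big).
\end{equation}
We write $\LL_\psi(\phi)$ for the Artin--Schreier sheaf with trace function $\psi(\Tr\phi)$.

\begin{example}\label{exroots}
Let $F\in\F_q[t,X]$ be irreducible and separable of degree $d\geq2$ in $X$. Let $\Delta\in\F_q[t]$ be the product of its leading coefficient and its discriminant. Take for $C$ the smooth projective model of $F=0$, and put $A=\{\Delta\neq0\}$. Let $h\in\F_q[t,X]$ satisfy $1\leq\deg_Xh<d$, and put $\K=\LL_\psi(h/w)$. By (\ref{residue}),
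$$K(P)=\sum_{F(t,\nu)\equiv0\ (P)}\e(h(t,\nu)/P).$$

We claim that $\K$ and its dual are nonresonant of order $2$. The dual is obtained by changing the sign of $h$, so we only treat $\K$. Condition (N1) holds because $\K$ extends to a local system across $w=\infty$.

The function $h$ on $C$ does not lie in $\F_q(t)$. By separability, all but finitely many fibers $t^{-1}(y)$ contain points $\xi_1,\xi_2$ with $h(\xi_1)\neq h(\xi_2)$. Put $E_y=[\xi_1]+[\xi_2]$. Then $\NN(\xi_1,\xi_2,\dots,\xi_m)$ is the Artin--Schreier sheaf of
$$\sum_{i=1}^m\frac{h(\xi_i)}{\prod_{j\neq i}(s_i-s_j)} .$$
This function has a simple pole along $s_1=s_2$, with residue $(h(\xi_1)-h(\xi_2))/\prod_{j\geq3}(s_1-s_j)$. So $\NN$ is a ramified local system of rank one, and (N2) follows.
\end{example}

\begin{example}\label{exkl}
Let $0\neq a\in\F_q[t]$. For $P\nmid a$ of degree $n$, define $\theta_P\in[0,\pi]$ by
$$\Kl(a;P)=\sum_{uu'\equiv a\ (P)}\e\big((u+u')/P\big)=2q^{n/2}\cos\theta_P .$$
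Let $\Kls$ be the Kloosterman sheaf on $\Gm$, normalized to have weight $0$. Up to this normalization, its stalk at $\alpha$ is $H^1_c(\{uu'=\alpha\},\LL_\psi(u+u'))$, and the other $H^j_c$ vanish. It has rank $2$ and trivial determinant, it is tame at $0$, and its geometric monodromy group is $SL_2$, see \cite[Theorems 4.1.1 and 11.1]{Ka2}.

Take $C=\PP^1$, $A=\{a\neq0\}$ and $\K=\Sym^k\Kls(a(t)/w^2)$ with $k\geq1$. By (\ref{residue}),
$$K(P)=(-1)^kU_k(\theta_P),\qquad U_k(\theta)=\frac{\sin(k+1)\theta}{\sin\theta}.$$

The local system $\K$ is self-dual and satisfies (N1). We check (N2) with $E_y=3[y]$. Let $m\geq3$ and put $v_i=\prod_{j\neq i}(s_i-s_j)$. For $i\neq j$, the ratio $v_i/v_j$ is nonconstant and invariant under scaling of $s$, while $v_i$ is homogeneous of positive degree. Hence $(v_i,v_j):\Conf_m\to\Gm^2$ is dominant, and the induced map on fundamental groups has image of finite index.

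Since $SL_2$ is connected, the Lie algebra $\mathfrak g\subset\mathfrak{sl}_2^m$ of the monodromy group of $\bigoplus_i\Kls(a(y)/v_i^2)$ surjects onto each pair of factors. The Goursat--Ribet argument gives $\mathfrak g=\mathfrak{sl}_2^m$. Indeed, the kernels of the projections other than the $i$-th each surject onto the $i$-th factor. So does their iterated bracket, and it lies in all these kernels. Thus $\NN$ is irreducible of rank greater than one, and $\K$ is nonresonant of order $3$.
\end{example}

\section{Vanishing Results and Local Cohomology at Infinity}

We keep the notation of \S\ref{setup} and assume that $\K$ is nonresonant of order $\kappa$. For $x\in C^n$, let $B(x)$ be the set of indices $i$ such that $t_i\notin A$, or $t_i=t_j$ for some $j\neq i$. We begin with the local statement.

\begin{thm}\label{local}
Let $y_1,\dots,y_r\in A$ be distinct points as in \emph{(N2)}. Let $\xi\in C^n$ be a point such that
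\begin{enumerate}
\item[(i)] $t(\xi_i)=\infty$ for at least one $i$;
\item[(ii)] $\sum_i[\xi_i]\geq E_{y_l}$ for $l=1,\dots,r$;
\item[(iii)] $|B(\xi)|\leq n/2$.
\end{enumerate}
Then $H^j(\U_\xi,\LL)=0$ for $j<r$.
\end{thm}

\begin{proof}
Put $B=B(\xi)$ and let $J$ be its complement. For $1\leq l\leq r$ put $I_l=\{i:t(\xi_i)=y_l\}$. These sets lie in $B$, since $\kappa\geq2$. Let $I_0$ be the rest of $B$. It contains the nonempty set $I_\infty=\{i:t(\xi_i)=\infty\}$. Below, $x$ is a variable point near $\xi$.

\medskip
\noindent\emph{Step 1: independent coordinates for the groups $I_l$.}
Put
$$z=\prod_{i\in I_\infty}t_i^{-1},\qquad
\lambda_i=\begin{cases}t-t_i&(i\notin I_\infty),\\ t/t_i-1&(i\in I_\infty),\end{cases}\qquad V_l=\prod_{i\notin I_l}\lambda_i .$$
The function $z$ and the coefficients of the polynomials $\lambda_i$ are regular at $\xi$. We have $z(\xi)=0$, and $g=z^{-1}\prod_i\lambda_i$ on $\U$. The polynomial $V_0$ is monic of degree $n_0=n-|I_0|$. On $\U$,
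\begin{equation}\label{wi}
\begin{aligned}
w_i&=V_0(t_i)\prod_{j\in I_0\setminus\{i\}}(t_i-t_j)&&(i\in I_0),\\
w_i&=z^{-1}V_l(t_i)\prod_{j\in I_l\setminus\{i\}}(t_i-t_j)&&(i\in I_l,\ l\geq1).
\end{aligned}
\end{equation}

Let $G_l=\sum_{i\in I_l}[t_i]$, a divisor on $\PP^1$. Over a neighborhood of $(\xi_i)_{i\in I_l}$ in $C^{I_l}$, let $S_l$ be the vector bundle with fiber $H^0(G_0,\OO(n_0-1))$ if $l=0$, and with fiber $H^0(G_l,\OO)$ if $l\geq1$. Near $\xi$ we define a morphism
$$\Phi:C^n\longrightarrow S_0\times S_1\times\dots\times S_r .$$
It records the points $x_i$ for $i\in B$, the restriction to $G_0$ of the section $V_0-t^{n_0}$ of $\OO(n_0-1)$, and the restriction of $V_l$ to $G_l$ for $l\geq1$.

We claim that $\Phi$ is smooth at $\xi$. The points $t(\xi_i)$ with $i\in J$ are distinct and lie in $A$. Hence the coefficients of the monic polynomial $v=\prod_{i\in J}(t-t_i)$ are \'etale coordinates on the factor $C^J$. For fixed $(x_i)_{i\in B}$, the map $\Phi$ is affine-linear in $v$. Its linear part is the restriction
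$$H^0(\PP^1,\OO(|J|-1))\longrightarrow\bigoplus_{l=0}^rH^0(G_l,\OO(|J|-1)),$$
followed by multiplication by a nowhere vanishing section on each $G_l$. The divisors $G_l$ are disjoint, and their total degree is $|B|\leq|J|$ by (iii). So this map is surjective, which proves the claim.

\medskip
\noindent\emph{Step 2: a product formula.}
The function $z$ is defined on $T_0=S_0$. For $l\geq1$ put $T_l=\A^1\times S_l$, with $z$ the first coordinate. The target of $\Phi$ is then the fiber product of the $T_l$ over $\A^1$. Let $o_l\in T_l$ be the image of $\xi$.

By (\ref{wi}), the $w_i$ with $i\in I_l$ are rational functions on $T_l$. Let $T_l^\circ$ be the open subset on which $z\neq0$ and, for $i\in I_l$, the $x_i$ lie in $C^\circ$, the $t_i$ are distinct and the $w_i$ are nonzero. It carries the local system
$$\LL_l=\bigotimes_{i\in I_l}(x_i,w_i)^*\K .$$
Near $\xi$, the set $\U$ is the preimage of the fiber product of the $T_l^\circ$, and
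$$\LL=\Phi^*(\boxtimes_l\LL_l)\otimes\bigotimes_{i\in J}(x_i,w_i)^*\K .$$

For $i\in J$, the function $1/w_i$ is $z$ times a unit at $\xi$. On $\U_\xi\times_\eta\bar\eta$ it therefore has compatible roots of all orders prime to $p$. By (N1) and Abhyankar's lemma, $(x_i,w_i)^*\K$ is constant there. Lemma \ref{psi}(b),(c) now shows that $\Psi_\xi(\U,\LL)$ is a direct sum of copies of
$$\bigotimes_{l=0}^r\Psi_{o_l}(T_l^\circ,\LL_l).$$
Each factor lies in degrees $\geq0$. By Lemma \ref{psi}(a), it is enough to show that the factors with $l\geq1$ have no $H^0$.

\medskip
\noindent\emph{Step 3: rescaling a group of roots.}
Fix $l\geq1$, put $m=|I_l|$, and number the indices in $I_l$ from $1$ to $m$. The group in question is $H^0(M,\LL_l)$, where $M=(T_l^\circ)_{o_l}\times_\eta\bar\eta$. Since $z:T_l\to\A^1$ is smooth, the Milnor fiber $(T_l)_{(o_l)}\times\bar\eta$ is irreducible. Hence its open subset $M$ is connected.

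Represent the fiber coordinate of $S_l$ by a polynomial $\bar V$ of degree less than $m$. Then $z,t_1,\dots,t_m$ and the coefficients of $\bar V$ are \'etale coordinates on $T_l$ at $o_l$. Let $V$ be the value of $\bar V$ at $o_l$, and put $\gamma=V(y_l)\neq0$. For $(\epsilon,s)\in\A^1\times\Conf_m$, set
$$z=\gamma\epsilon^{m-1},\qquad t_i=y_l+\epsilon s_i,\qquad\bar V=V .$$
These formulas define a morphism $\varphi:Y\to T_l$, where $Y$ is an \'etale neighborhood of $Y_0=\{0\}\times\Conf_m$, and $\varphi(Y_0)=\{o_l\}$. By (\ref{wi}),
$$\varphi^*w_i=\gamma^{-1}V(y_l+\epsilon s_i)\prod_{j\neq i}(s_i-s_j),$$
which is a unit along $Y_0$. After shrinking $Y$, the complement of $Y_0$ maps into $T_l^\circ$, and $\varphi^*\LL_l$ extends to a local system on $Y$. Its restriction to $Y_0$ is $\NN=\NN(\xi_1,\dots,\xi_m)$.

Extend $\bar\eta$ to a geometric generic point of the $\epsilon$-line. Since $Y$ is smooth over this line, the nearby cycles of $\varphi^*\LL_l$ are $\NN$. The base change morphism for nearby cycles thus gives a map
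$$H^0(M,\LL_l)\longrightarrow H^0(\Conf_m,\NN).$$
On the stalk at a point of $Y_0$, it pulls a section back to the nonempty Milnor fiber of $Y$ at that point. A nonzero section of a local system on the connected scheme $M$ vanishes nowhere, so the map is injective. Its target is zero by (ii) and (N2).
\end{proof}

We now pass from local to global cohomology by iterating the argument of \cite[Theorem 3.2]{DM}.

\begin{thm}\label{global}
Let $r\geq1$, put $b=(\kappa+1)r+1$, and assume $n\geq4b$. Let $X$ be a connected component of $C^n$ in which every component of $C$ occurs at least $b$ times as a factor. Then
$$H^j(\U\cap X,\LL)=0\qquad\text{for }j<r .$$
\end{thm}

\begin{proof}
Let $\mathcal P$ be the derived direct image of $\LL$ from $\U\cap X$ to $X$. It lies in $\pD^{\geq n}$, and its hypercohomology is $H^*(\U\cap X,\LL)$. Choose $y_1,\dots,y_r$ as in (N2) and a point $e_1\in C$ above $\infty$. Write
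$$[e_1]+\sum_{l=1}^rE_{y_l}=[e_1]+\dots+[e_c],\qquad c=\kappa r+1=b-r .$$
For $0\leq\alpha\leq c$, let $Z_\alpha\subset X$ be the closed set on which $\sum_i[x_i]\geq[e_1]+\dots+[e_\alpha]$. Thus $Z_0=X$.

Let $\alpha<c$, and let $C_1$ be the component of $C$ containing $e_{\alpha+1}$. The part of the divisor $\sum_i[x_i]-[e_1]-\dots-[e_\alpha]$ lying on $C_1$ defines a proper morphism
$$\pi:Z_\alpha\longrightarrow\Sym^{n'}C_1,\qquad n'\geq b-\alpha\geq1 .$$
Its fibers have dimension at most $n-b$. The set $Z_{\alpha+1}$ is the preimage of the Cartier divisor $\{D\geq[e_{\alpha+1}]\}$, whose complement $\Sym^{n'}(C_1\setminus\{e_{\alpha+1}\})$ is affine.

By Lemma \ref{perv}(c) and induction, $\mathcal P|Z_\alpha\in\pD^{\geq n-\alpha}$ for all $\alpha\leq c$. By Lemma \ref{perv}(b), its direct image under $\pi$ lies in $\pD^{\geq b-\alpha}$. Artin's theorem gives
$$H^j_c(Z_\alpha\setminus Z_{\alpha+1},\mathcal P)=0\qquad\text{for }j<b-\alpha .$$
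Since $b-\alpha>r$, restriction from $Z_\alpha$ to $Z_{\alpha+1}$ is injective on $H^j$ for $j<r$. Composing these maps, we get
\begin{equation}\label{inj}
H^j(\U\cap X,\LL)\hookrightarrow H^j(Z_c,\mathcal P)\qquad(j<r).
\end{equation}

Let $W\subset Z_c$ be the closed set on which $|B(x)|\geq2b$. At a point of $W$, the $t_i$ take at most $n-|B(x)|/2\leq n-b$ distinct values in $A$. As $\PP^1\setminus A$ is finite, $\dim W\leq n-b$. By Lemma \ref{perv}(b), $H^j_W(Z_c,\mathcal P)=0$ for $j<(n-c)-(n-b)=r$. So the right side of (\ref{inj}) injects into $H^j(Z_c\setminus W,\mathcal P)$.

Every point of $Z_c\setminus W$ satisfies the hypotheses of Theorem \ref{local}, because $2b\leq n/2$. Hence the stalks of $\mathcal P$ on this set lie in degrees $\geq r$, and so does its hypercohomology.
\end{proof}

\begin{cor}\label{bound}
In the situation of \S\ref{sums}, assume that the dual of $\K$ is nonresonant of order $\kappa$. If $r$ is an integer with $(\kappa+1)r+1\leq n/\max(4,f)$, then
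$$\Big|\sum_{\deg P=n}K(P)\Big|\leq q^{n-r/2}\sum_{i=0}^{n-1}b_c(\V,\LL_{\rho_i}).$$
\end{cor}

\begin{proof}
We may assume $f\mid n$. Theorem \ref{global} for the dual of $\K$, together with Poincar\'e duality, gives $H^j_c(\U',\LL)=0$ for $j>2n-r$. For $r\leq0$ this is trivial. The same vanishing holds for
$$H^j_c(\V',\LL_\rho)=(H^j_c(\U',\LL)\otimes\rho)^{S_n}.$$
By \cite[Th\'eor\`eme 3.3.1]{De2}, the eigenvalues of Frobenius on this space have absolute value at most $q^{j/2}$. Now use Proposition \ref{trace}.
\end{proof}

\section{Explicit Bounds via Hyperplane Sections}

Let $X$ be a closed subvariety of dimension $N$ in a projective space, and let $K$ be a perverse sheaf on $X$. For a linear form $\sigma$, put $X_\sigma=\{\sigma\neq0\}$. Let $K_\sigma$ be the extension by zero of $K|X_\sigma$, which is again perverse.

Let $X^{(j)}$ be a general linear section of codimension $j$. Put
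$$\chi_j(K)=\chi(X^{(j)},K),\qquad\gamma_j(K)=(-1)^j\big(\chi_j(K)-2\chi_{j+1}(K)+\chi_{j+2}(K)\big).$$
Both vanish for $j>N$. The number $\gamma_j(K)$ is the compactly supported Euler characteristic of the perverse sheaf $(K|X^{(j)})[-j]$ on the complement of two general hyperplanes.

\begin{lemma}\label{semi}
We have $\gamma_j(K)\geq0$, and $\gamma_j(K_\sigma)\leq\gamma_j(K)+\gamma_{j+1}(K)$ for every $\sigma$.
\end{lemma}

\begin{proof}
We first show that, for every $\sigma$ and a general $\sigma'$,
\begin{equation}\label{sandwich}
0\leq\chi_c(X_\sigma\cap X_{\sigma'},K)\leq\gamma_0(K).
\end{equation}
Let $Q$ be the derived direct image to $X$ of $K_\sigma|X_{\sigma'}$, and let $i$ be the inclusion of $\{\sigma'=0\}$. The complex $Q$ is perverse, and Lemma \ref{perv}(d) gives a triangle
\begin{equation}\label{tri}
K_\sigma\longrightarrow Q\longrightarrow i_*i^*K_\sigma[-1]\longrightarrow .
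\end{equation}
So $\chi(X,Q)$ is the middle term of (\ref{sandwich}), and $Q$ vanishes on $\{\sigma=0\}$. Thus
$$H^*(X_{\sigma'},K_\sigma)=H^*(X,Q)=H^*_c(X_\sigma,Q).$$
By Artin's theorem, the left side lies in degrees $\leq0$ and the right side in degrees $\geq0$. This proves the first inequality.

For the second, choose a general linear form $\tau$ and put $\sigma_\lambda=\sigma+\lambda\tau$ for $\lambda\in\A^1$. On $X\times\A^1$, extend the perverse sheaf $K\boxtimes\Ql[1]$ by zero from $\{\sigma_\lambda\neq0\}$. Form $Q$ and the triangle (\ref{tri}) from this sheaf as before, with $\sigma'$ general.

The open sets $\{\sigma'\neq0\}$ and $\{\sigma_\lambda\neq0\}$ are affine over $\A^1$. By the same two applications of Artin's theorem, the direct image $R$ of $Q$ to $\A^1$ is perverse. Proper base change and the triangle give
$$-\chi(R_\lambda)=\chi_c(X_{\sigma_\lambda}\cap X_{\sigma'},K)\qquad\text{for every }\lambda .$$
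For general $\lambda$ this is $\gamma_0(K)$. A perverse sheaf on a curve lies in degrees $-1$ and $0$, and its $\mathcal H^{-1}$ has no sections with finite support. Therefore
$$-\chi(R_0)\leq\dim\mathcal H^{-1}(R)_0\leq\rk\mathcal H^{-1}(R)=\gamma_0(K),$$
which proves (\ref{sandwich}).

Applied to $K'=(K|X^{(j)})[-j]$, this gives $\gamma_j(K)=\gamma_0(K')\geq0$. Applied to $K'_{\sigma''}$ with $\sigma''$ general, it gives
$$\gamma_j(K_\sigma)\leq\gamma_0(K'_{\sigma''})=(-1)^j(\chi_j-3\chi_{j+1}+3\chi_{j+2}-\chi_{j+3})(K).$$
The right side is $\gamma_j(K)+\gamma_{j+1}(K)$.
\end{proof}

\begin{prop}\label{linear}
Let $\sigma_0,\dots,\sigma_s$ be arbitrary linear forms, and let $Z\subset X$ be given by $\sigma_0\neq0$ and $\sigma_1=\dots=\sigma_s=0$. Then
$$b_c(Z,K)\leq16\cdot3^s\cdot16^N\max_j|\chi_j(K)| .$$
\end{prop}

\begin{proof}
Put $\gamma(K)=\sum_j\gamma_j(K)$. From the definition and its inverse $\chi_j=\sum_{i\geq0}(-1)^{i+j}(i+1)\gamma_{i+j}$, we get
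$$\gamma(K)\leq4(N+1)\max_j|\chi_j(K)|,\qquad|\chi_j(K)|\leq(N+1)\gamma(K).$$

Let $K'=(K|X^{(1)})[-1]$. By Lemma \ref{perv}(a),(d), $H^j(X,K)$ injects into $H^{j+1}(X^{(1)},K')$ for $j<0$. It is a quotient of $H^{j-1}(X^{(1)},K')$ for $j>0$. The remaining group $H^0$ is controlled by the Euler characteristic, so
$$b_c(X,K)\leq|\chi_0(K)|+4\,b_c(X^{(1)},K').$$
By induction,
$$b_c(X,K)\leq\sum_j4^j|\chi_j(K)|\leq2(N+1)4^N\gamma(K).$$

For $I\subset\{1,\dots,s\}$, let $K_I$ be obtained by applying the operation $K\mapsto K_\sigma$ for $\sigma_0$ and for each $\sigma_i$ with $i\in I$. The triangles $K_\sigma\to K\to K|\{\sigma=0\}$ give $b_c(Z,K)\leq\sum_Ib_c(X,K_I)$. Lemma \ref{semi} gives $\gamma(K_I)\leq2^{|I|+1}\gamma(K)$. Altogether
$$b_c(Z,K)\leq16(N+1)^2\,3^s\,4^N\max_j|\chi_j(K)|,$$
and $(N+1)^2\leq4^N$.
\end{proof}

Let $\varpi:(\PP^1)^n\to\PP^n$ be the quotient by $S_n$. For a representation $\rho$ of $S_n$, put $\SH_\rho=(\varpi_*\Ql\otimes\rho)^{S_n}$. Since $\varpi$ is finite, $\SH_\rho[n]$ is perverse. We identify the monic polynomials of degree $n$ with $\A^n\subset\PP^n$. On the squarefree ones, $\SH_\rho$ is the local system defined by $\rho$.

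\begin{lemma}\label{euler}
Embed $X=\PP^M\times\PP^n$ by $\OO(D,1)$, where $D\geq1$. Then, for all $j$,
$$|\chi(X^{(j)},\Ql\boxtimes\SH_\rho)|\leq(24D)^{M+n}\dim\rho .$$
\end{lemma}

\begin{proof}
Let $Y$ be the preimage of $X^{(j)}$ in $\widetilde X=\PP^M\times(\PP^1)^n$. We first check that $Y$ is smooth of codimension $j$, or empty.

Consider the points of $\widetilde X$ with exactly $c$ distinct coordinates in $\PP^1$. They form a set of dimension $M+c$. At such a point the differential of $\widetilde X\to X$ has rank $M+c$, because the polynomials $g/(t-y)$, for the distinct roots $y$ of $g$, are linearly independent modulo $g$. So the $j$-tuples of linear forms that vanish at this point with dependent differentials have codimension at least $M+c+1$. Hence a general tuple satisfies the Jacobian criterion everywhere.

The tuples satisfying this criterion form an open subscheme of an affine space over $\mathbb Z[1/\ell]$, and this subscheme is connected. By smooth and proper base change, the $S_n$-modules $H^i(Y)$ are the same as over $\mathbb C$. There the Lefschetz fixed point formula bounds our Euler characteristic by
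$$\frac{\dim\rho}{n!}\sum_{\sigma\in S_n}|\chi(Y^\sigma)| .$$

Let $\sigma$ have cycles of lengths $n_1,\dots,n_c$. Then $Y^\sigma$ is a smooth complete intersection of $j$ divisors in $\PP^M\times(\PP^1)^c$. They have class $H=DH_0+\sum_in_iH_i$, where $H_0,\dots,H_c$ are the hyperplane classes of the factors. Hence
$$\chi(Y^\sigma)=\int(1+H_0)^{M+1}\prod_{i=1}^c(1+2H_i)\cdot\frac{H^j}{(1+H)^j}.$$
The coefficients of the factors before the fraction sum to $2^{M+1}3^c$. Those of the fraction, up to degree $M+c$, have absolute value at most $2^{M+c}$. Every monomial in $H,H_0,\dots,H_c$ has integral between $0$ and
$$\int H^{M+c}=\frac{(M+c)!}{M!}D^Mn_1\cdots n_c\leq2^{M+c}D^M\,c!\,n_1\cdots n_c .$$
Thus $|\chi(Y^\sigma)|\leq2(8D)^M12^n\,c!\,n_1\cdots n_c$.

There are $n!/(n_1\cdots n_c)$ permutations with an ordering of their cycles that gives the lengths $(n_1,\dots,n_c)$. So the average of $c!\,n_1\cdots n_c$ over $S_n$ is the number $2^{n-1}$ of compositions of $n$. The lemma follows.
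\end{proof}

\begin{cor}\label{betti}
Let $Z\subset\A^M\times\A^n$ be defined by $s$ equations, of degree at most $D$ on the first factor and at most $1$ on the second. Let $\phi$ be a linear function. Then
$$b_c(Z,\SH_\rho\otimes\LL_\psi(\phi))\leq256\cdot3^s(384D)^{M+n}\dim\rho .$$
\end{cor}

\begin{proof}
The equations homogenize to sections of $\OO(D,1)$, and $\A^M\times\A^n$ is the set where another such section is nonzero. Proposition \ref{linear} and Lemma \ref{euler} give
$$b_c(Z,\SH_\rho)\leq\beta:=16\cdot3^s(384D)^{M+n}\dim\rho .$$
They also give the bound $3\beta$ on each fiber of $\phi:Z\to\A^1$. So the generic ranks of the sheaves $\mathcal F^j=R^j\phi_!\SH_\rho$ have sum at most $3\beta$.

For any sheaf $\mathcal F$ on $\A^1$ we have $\dim H^2_c(\A^1,\mathcal F)\leq\rk\mathcal F$. The only differentials in the Leray spectral sequence go from an $H^0_c$ to an $H^2_c$. Therefore
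$$\sum_jb_c(\A^1,\mathcal F^j)\leq\beta+2\cdot3\beta .$$

Twisting $\mathcal F$ by $\LL_\psi$ does not change $\dim H^0_c$. It changes the Swan conductor at infinity by at most $\rk\mathcal F$, since $\LL_\psi$ has slope $1$. By the Grothendieck--Ogg--Shafarevich formula, $\chi_c$ changes by at most $\rk\mathcal F$ as well. From $b_c=2\dim H^0_c+2\dim H^2_c-\chi_c$ we get
$$b_c(\A^1,\mathcal F\otimes\LL_\psi)\leq b_c(\A^1,\mathcal F)+3\rk\mathcal F .$$
The twisted Leray spectral sequence now gives the bound $7\beta+9\beta=16\beta$.
\end{proof}

\section{Equidistribution to Prime Moduli}

\subsection{Roots of Polynomial Congruences}

\begin{thm}\label{roots}
For every $d\geq2$ there is an effectively computable constant $C_d$ with the following property. Let $\F_q$ be any finite field. Let $F\in\F_q[t,X]$ be irreducible and separable of degree $d$ in $X$, and let $h\in\F_q[t,X]$ satisfy $1\leq\deg_Xh<d$. Then, for all $n\geq1$,
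$$\Big|\sum_{\deg P=n}\ \sum_{F(t,\nu)\equiv0\ (P)}\e(h(t,\nu)/P)\Big|\leq C_d^{\,n+\deg_tF+\deg_th}\ q^{\,n+1-n/(12d)} .$$
\end{thm}

\begin{proof}
We use Example \ref{exroots} and put $H=n+\deg_tF+\deg_th$. At most $2d\deg_tF$ primes divide $\Delta$, and $F$ has at most $d$ roots modulo each of them. So these primes can be ignored.

For the other primes we apply Corollary \ref{bound} with $\kappa=2$. Since $\max(4,f)\leq2d$, we may take $r=\lfloor n/(6d)-1/3\rfloor$. Then $n-r/2\leq n+1-n/(12d)$. It remains to bound the Betti numbers.

By Lagrange interpolation, $\V$ is the variety of pairs $(g,\nu)$ in which $g$ is monic, squarefree, prime to $\Delta$ and of degree $n$, while $\deg\nu<n$ and $g\mid F(t,\nu)$. It is therefore defined by comparing coefficients in
$$F(t,\nu)=gQ_1,\qquad h(t,\nu)=\varrho+gQ_2,\qquad\Delta g'u=1+gQ_3 .$$
Here $\varrho$ and $u$ have degree less than $n$, and the auxiliary polynomials $\varrho,u,Q_1,Q_2,Q_3$ are determined by $(g,\nu)$. All the polynomials involved have degree at most $2dH$. So there are $O(dH)$ variables and equations. The equations have degree at most $1$ in the coefficients of $g$, and at most $d$ in the other variables.

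Let $\phi$ be the coefficient of $t^{n-1}$ in $\varrho$. On $\U$ it equals $\sum_ih(x_i)/w_i$, so $\LL_\rho=\SH_\rho\otimes\LL_\psi(\phi)$. Corollary \ref{betti} bounds $\sum_ib_c(\V,\LL_{\rho_i})$ by $2^{n-1}(384d)^{O(dH)}$, with an absolute implied constant. This proves the theorem.
\end{proof}

Let $\T=\F_q((t^{-1}))/\F_q[t]$, the analogue of $\mathbb R/\mathbb Z$, with its Haar probability measure.

\begin{cor}\label{equi}
Let $F$ be as above, let $f$ be the number of geometric components of $F=0$, and assume $q>C_d^{12d}$. Let $R_n$ be the set of pairs $(P,\nu)$, where $P$ is a prime of degree $n$ and $\nu$ is a root of $F$ modulo $P$. As $n\to\infty$ through multiples of $f$, the points
$$\Big(\frac\nu P,\frac{\nu^2}P,\dots,\frac{\nu^{d-1}}P\Big),\qquad(P,\nu)\in R_n,$$
become equidistributed in $\T^{d-1}$. More precisely, there is $\delta=\delta(q,d)>0$ such that the proportion of them in any coset $\mathcal B$ of an open subgroup is $\operatorname{vol}(\mathcal B)+O_{F,\mathcal B}(q^{-\delta n})$.
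\end{cor}

For large $n$ not divisible by $f$, the set $R_n$ is empty.

\begin{proof}
Weil's bound for the curve $C$ gives $|R_n|=fq^n/n+O_F(q^{n/2})$ when $f\mid n$. The indicator function of $\mathcal B$ is a finite linear combination of the characters $\alpha\mapsto\e(\sum_jh_j\alpha_j)$, with $h_j\in\F_q[t]$. The trivial character contributes $\operatorname{vol}(\mathcal B)|R_n|$. To each of the others apply Theorem \ref{roots} with $h=\sum_{j=1}^{d-1}h_jX^j$, and use $C_d<q^{1/(12d)}$.
\end{proof}

\subsection{Kloosterman Sums}
We keep the notation of Example \ref{exkl}.

\begin{thm}\label{kloos}
There is an absolute constant $C_0>1$ such that, for every finite field $\F_q$, every nonzero $a\in\F_q[t]$ and all $k,n\geq1$,
$$\Big|\sum_{\deg P=n,\ P\nmid a}U_k(\theta_P)\Big|\leq C_0^{\,k(n+\deg a)}\ q^{\,1+31n/32} .$$
\end{thm}

\begin{proof}
Apply Corollary \ref{bound} with $\kappa=3$, $f=1$ and $r=\lfloor n/16-1/4\rfloor$. Then $n-r/2\leq1+31n/32$. Here $\V$ is the space of monic squarefree polynomials $g$ of degree $n$ that are prime to $a$.

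To bound the Betti numbers, let $Z$ be defined by
$$u_ju_j'=a+gQ_j\quad(1\leq j\leq k),\qquad ag'u=1+gQ,$$
where $u_j,u'_j,u$ have degree less than $n$. There are $O(k(n+\deg a))$ variables and equations, and Corollary \ref{betti} applies with $D=2$. Let $\phi$ be the coefficient of $t^{n-1}$ in $\sum_j(u_j+u_j')$, and let $\pi:Z\to\V$ be the projection.

After pullback to $\U$, the fiber of $\pi$ is the product of the $kn$ hyperbolas $u_j(t_i)u_j'(t_i)=a(t_i)$. On it we have $\phi=\sum_{i,j}(u_j(t_i)+u_j'(t_i))/w_i$. By the K\"unneth formula, the pullback of $R\pi_!\LL_\psi(\phi)$ to $\U$ is
$$\bigotimes_{i=1}^n\Kls(a(t_i)/w_i^2)^{\otimes k}\,[-kn].$$
The action of $S_n$ is the permutation action twisted by $\sgn^k$, since each of the $n$ factors lies in degree $k$.

Now $\Sym^k\Kls$ is a direct summand of $\Kls^{\otimes k}$. Hence $\LL_\rho[-kn]$ is a direct summand of $R\pi_!(\SH_{\rho\otimes\sgn^k}\otimes\LL_\psi(\phi))$. Corollary \ref{betti} gives the required bound for $\sum_ib_c(\V,\LL_{\rho_i})$.
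\end{proof}

\begin{cor}\label{st}
Fix a nonzero $a\in\F_q[t]$.

\noindent (i) If $q\geq C_0^{64}$, then
$$\sum_{\deg P=n,\ P\nmid a}q^{-n/2}\Kl(a;P)\ll_{a,q}q^{63n/64}.$$

\noindent (ii) There is an absolute constant $C_1$ such that, for every $q$ and every interval $I\subset[0,\pi]$,
$$\limsup_{n\to\infty}\Big|\frac n{q^n}\,\#\{P:\deg P=n,\ \theta_P\in I\}-\frac2\pi\int_I\sin^2\theta\,d\theta\Big|\leq\frac{C_1}{\log q}.$$
In particular, for $q$ larger than an absolute constant, each sign of $\Kl(a;P)$ occurs for a positive proportion of the primes of every large degree.
\end{cor}

\begin{proof}
Part (i) is the case $k=1$ of Theorem \ref{kloos}.

For (ii), put $L=\lfloor\log q/(64\log C_0)\rfloor$. By Theorem \ref{kloos}, the average of $U_k(\theta_P)$ over the primes of degree $n$ tends to $0$ for $1\leq k\leq L$. The functions $1,U_1,\dots,U_L$ are orthonormal for the Sato--Tate measure, and they span the even trigonometric polynomials of degree at most $L$. So the average of any such polynomial tends to its Sato--Tate integral.

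Selberg's construction \cite[Chapter 1]{Mo} gives two such polynomials that bound the indicator function of $I$ from above and below, and whose integrals differ by $O(1/(L+1))$. This proves (ii).
\end{proof}

\begin{remark}
The range of vanishing in Theorem \ref{global} does not depend on $k$, but $\LL$ has rank $(k+1)^n$ in Example \ref{exkl}. For fixed $q$ our estimates therefore reach only finitely many $k$, which is why an error remains in Corollary \ref{st}(ii). In Example \ref{exroots} the local system has rank one for every $h$, and a single lower bound on $q$ suffices for all the Weyl sums.
\end{remark}

\end{document}
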